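\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\W}{\widehat W}
\newcommand{\ui}{\underline i}

\begin{document}
\title[Reducedness of Schubert schemes for $C_\ell^{(1)}$]{Reducedness of Schubert schemes for $C_\ell^{(1)}$ by using a larger Kac--Moody algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Finkelberg--Mirkovi\'c Schubert schemes in the affine Grassmannian of type $C_\ell$ are reduced. This was the last type for which the reducedness conjecture was undecided. Generation of the ideals is obtained by moving Demazure modules, with root vectors, inside a standard module of a Kac--Moody algebra with $\ell$ additional simple roots. The proof works in any characteristic and on every connected component, in type $A_\ell$ as well. By a related argument we prove that the Rapoport--Zink local models for symplectic groups over ramified extensions are flat at every parahoric level.
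\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a simple complex algebraic group and
$$
\Gr=G((t))/G[[t]]
$$
its affine Grassmannian. For a dominant coweight $\lambda$ let $X^\lambda\subset\Gr$ be the closure of the $G[[t]]$-orbit of $t^{-\lambda}$. The class of a loop $g$ belongs to $X^\lambda$ exactly when
\begin{equation}\label{E:FM}
t^{\langle\lambda,\eta\rangle}\,g\in\operatorname{End}(V_\eta)[[t]]
\end{equation}
for every irreducible representation $V_\eta$ with highest weight $\eta$. These conditions, introduced by M.~Finkelberg and I.~Mirkovi\'c in \cite{FM}, define a closed subscheme of $\Gr$. The reducedness conjecture says that this subscheme is $X^\lambda$. The question also arises in the quantization of transversal slices by Yangians (cf.\ \cite{KWWY, KMW}).

After partial results in \cite{KMW}, the conjecture was proved for $SL_n$ by J.~Kamnitzer, D.~Muthiah, A.~Weekes and O.~Yacobi in \cite{KMWY}. Recently M.~Besson, J.~Hong and H.~Yu gave in \cite{BHY} counterexamples in every type other than $A_\ell$ and $C_\ell$. They point out that type $C_\ell$ remains open, and that \cite{KMWY} does not treat the non-neutral components for $PGL_n$. Here we prove both cases, and so decide the conjecture for every simple group (Theorem \ref{T:main} and Corollary \ref{C:all types}).

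We impose the conditions (\ref{E:FM}) one step at a time. At each step we must show that the entries of the leading coefficient of an exterior power $\wedge^ig$ generate a radical ideal. On a suitable Schubert variety $X_w$ in the affine flag variety only one entry survives, and it has simple zeros. To pass from this entry to the whole ideal we have to control the Demazure module $V_w(\Lambda)$ shifted by the fundamental weight $\omega_i$.

For this we use a construction which resembles that of M.~Primc and G.~Trup\v cevi\'c in \cite{PT}. They place a standard $C_\ell^{(1)}$-module inside a standard $C_{2\ell}^{(1)}$-module, and with $\ell$ root vectors of the larger algebra they carry their vectors into a subspace where linear independence is known. We also add $\ell$ simple roots, but we attach them differently: our larger algebra $\mathfrak g'$ is not $C_{2\ell}^{(1)}$, and its Demazure modules take the place of the Feigin--Stoyanovsky subspace. We have
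$$
V_w(\Lambda)\subset V(\Lambda)\subset V(\Lambda')\supset V_{s_{\ui}w}(\Lambda'),
$$
and the new root vectors $f_{\underline1},\dots,f_{\underline\ell}$ give maps
$$
f_{\ui}\colon V_w(\Lambda)\to V_{s_{\ui}w}(\Lambda')
$$
which shift weights by $\omega_i$ and are bijective onto a homogeneous component.

The step by step argument also applies to chains of lattices. M.~Rapoport and Th.~Zink conjectured in \cite{RZ} that their local models are flat. This is false in general, but it has remained a conjecture for the Weil restriction of $GSp_{2\ell}$ along a ramified extension (cf.\ \cite{PR1, PRS}). Flatness is proved in \cite{DP} for $\ell=1$ and a self-dual lattice, and in \cite{G1} for unramified extensions. For ramified extensions U.~G\"ortz proved topological flatness in \cite{G2}. To our knowledge reducedness of the special fibre has been open. We prove it, and with it flatness, in Theorem \ref{T:flat}. The corresponding question for $GL_n$ is settled in \cite{MWY}.

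Several ingredients come from earlier work. Adding equations one at a time is in the spirit of the principal radical systems of \cite{HE}, and reducedness of intersections of Schubert varieties is used for similar purposes in \cite{G1, KMWY, MWY}. P.~Polo used an enlargement of the group in \cite{Po} to study shifted Demazure modules in finite type $A$. Our Lemma \ref{L:extension} can also be derived from the results on Bott--Samelson varieties behind \cite{K1} and \cite{M2}. The exclusion of the roots $\epsilon_a+\epsilon_b$ in Lemma \ref{L:simple zeros} parallels the description of covers in affine Weyl groups by the quantum Bruhat graph in \cite{LS}.

\section{Schubert varieties for affine Lie algebras}

\subsection{Affine flag varieties}
Let $k$ be an algebraically closed field of any characteristic, and let $V=k^n$ with basis $e_1,\dots,e_n$. We consider two cases:
\begin{itemize}
\item type $A_\ell$: $n=\ell+1$, $G=SL_n$, $H=GL_n$, and $c$ is the determinant;
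\item type $C_\ell$: $n=2\ell$, $G=Sp_n$, $H=GSp_n$, and $c$ is the multiplier. The alternating form pairs $e_a$ with $e_{n+1-a}$.
\end{itemize}
Let $T\subset B\subset G$ be the diagonal and the upper triangular subgroups, $w_0$ the longest element of the Weyl group, $\epsilon_a$ the weight of $e_a$, and $\omega_i=\epsilon_1+\dots+\epsilon_i$. Let $I\subset G[[t]]$ be the preimage of $B$ under evaluation at $t=0$.

Fix $N\in\Z$. For a $k$-algebra $R$ set
$$
\mathcal G_N(R)=\{g\in H(R((t)))\mid c(g)=t^{-N}\}.
$$
We have the ind-schemes and the projection
$$
\pi\colon\Fl=\mathcal G_N/I\longrightarrow\Gr=\mathcal G_N/G[[t]].
$$
The map $\mathcal G_N\to\Gr$ has Zariski local sections, so $\pi$ is a locally trivial fibration with fibre $G/B$. There is a monomial matrix $\tau\in\mathcal G_1$ which normalizes $I$, and $g\tau^NI\mapsto gI$ identifies $\Fl$ with $G((t))/I$, equivariantly for $G((t))$.

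Let $\W$ be the affine Weyl group. The $I$-orbits in $\Fl$ are indexed by $w\in\W\tau^N$, and their closures are the Schubert varieties $X_w$. Length and Bruhat order are carried over from $\W$. The real roots are $\beta=\gamma+r\delta$, where $\gamma$ is a root of $G$ and $r\in\Z$. Such a root is positive if $r>0$, or if $r=0$ and $\gamma>0$. For $\beta>0$ we have $ws_\beta<w$ if and only if $w\beta<0$, and then we call $\beta$ an inversion of $w$.

For a character $\chi$ of $T$ let $\cL(\chi)$ be the line bundle on $\Fl$ whose local sections are the functions with $F(gb)=\chi(b)F(g)$ for $b\in I$. Let $\cO(1)$ be the ample generator of the Picard group of $\Gr$. If $\chi$ is dominant and $d$ is large, then $\pi^*\cO(d)\otimes\cL(\chi)$ is the line bundle $\cL_\Lambda$ of a dominant affine weight $\Lambda$.

\subsection{Schubert varieties and Demazure modules}
By a Schubert union we mean a finite union of Schubert varieties with its reduced structure. All intersections below are scheme-theoretic. For a $B$-module $U$ we denote by $\Ind_B^GU$ the space of morphisms $F\colon G\to U$ with $F(ab)=b^{-1}F(a)$ for $b\in B$.

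We use five known facts. The first two hold over $k$ for any symmetrizable Kac--Moody algebra (see \cite{M1, M2, L}, and \cite{K2} in characteristic zero). Standard modules $V(\Lambda)$ and their Demazure submodules $V_w(\Lambda)$ are obtained from the usual $\Z$-forms.

\begin{enumerate}
\item[(S1)] Schubert varieties are normal, and an intersection of Schubert unions is reduced.
\item[(S2)] For dominant $\Lambda$ the space $H^0(X_w,\cL_\Lambda)$ is dual to $V_w(\Lambda)\subset V(\Lambda)$. In particular, restriction of sections from $X_v$ to $X_w\subset X_v$ is surjective. Let $K$ be the semisimple group of a subdiagram of finite type, with Borel subgroup $B_K$. Then $KX_w$ is a Schubert variety, and the natural map
$$
H^0(KX_w,\cL_\Lambda)\to\Ind_{B_K}^KH^0(X_w,\cL_\Lambda)
$$
is bijective.
\item[(S3)] The varieties $X_w\subset\Fl$ are the Schubert varieties of the affine Kac--Moody algebra of type $A_\ell^{(1)}$ or $C_\ell^{(1)}$, and $\Fl$ is their inductive limit. So every closed subscheme of finite type is contained in some $X_w$ (see \cite{Fa, PR2}).
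\item[(S4)] (Chevalley's formula, cf.\ \cite{M1, K2}.) A section of $\cL(\chi)$ on $X_w$ without zeros on the open $I$-orbit has the divisor
$$
\sum\langle\chi,\gamma^\vee\rangle\,X_{ws_\beta},
$$
summed over the inversions $\beta=\gamma+r\delta$ for which $X_{ws_\beta}$ has codimension one in $X_w$.
\item[(S5)] For $1\le i\le\ell$ every element of $\Ind_B^Gk_{-\omega_i}$ has the form $a\mapsto\langle u^*,a(e_1\wedge\dots\wedge e_i)\rangle$ with $u^*\in(\wedge^iV)^*$. For $Sp_n$ in positive characteristic see \cite{DC}.
\end{enumerate}

Since $\pi$ is smooth and surjective, (S1) and the last assertion of (S3) hold for $\Gr$ too. A Cartier divisor in a normal variety has no embedded components. So if all coefficients in (S4) are at most $1$, then the zero scheme of the section is a Schubert union.

\begin{lemma}\label{L:gluing}
In $\Fl$ or $\Gr$, let $Z$ be a Schubert union, $X$ a Schubert variety and $D$ a closed sub-ind-scheme. Assume that every point of $Z$ lies in $X$ or in $D$, and that $D\cap X$ is a Schubert union. Then $D\cap Z$ is reduced.
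\end{lemma}
\begin{proof}
Let $f$ be a local function on $Z$ which vanishes at all points of $D\cap Z$. By (S1) the scheme $(D\cap X)\cap Z$ is reduced. Hence locally there is $h$ in the ideal of $D\cap Z$ such that $f=h$ on $X\cap Z$. Then $f-h$ vanishes at every point of $Z$, so $f=h$.
\end{proof}

\subsection{Finkelberg--Mirkovi\'c Schubert schemes}
By a coweight we mean $\lambda=(\lambda_1,\dots,\lambda_n)\in\Z^n$ such that the diagonal matrix $t^{-\lambda}$ lies in $\mathcal G_N$. So $\sum\lambda_a=N$ in type $A_\ell$, and $\lambda_a+\lambda_{n+1-a}=N$ in type $C_\ell$. A coweight is determined by the numbers
$$
m_i(\lambda)=\lambda_1+\dots+\lambda_i,\qquad 1\le i\le\ell,
$$
which may be arbitrary integers. It is dominant if $\lambda_1\ge\dots\ge\lambda_{\ell+1}$.

The $G[[t]]$-orbits in $\Gr$ are the orbits $\Gr^\lambda$ of $t^{-\lambda}$ with $\lambda$ dominant. The closure $X^\lambda$ of $\Gr^\lambda$ consists of the orbits $\Gr^\nu$ with $m_i(\nu)\le m_i(\lambda)$ for all $i$. On $\Gr^\nu$ the matrix $\wedge^ig$ has a pole of order exactly $m_i(\nu)$.

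Let $D_i(m)\subset\Gr$ be the closed sub-ind-scheme on which all $i\times i$ minors of $g$ lie in $t^{-m}R[[t]]$, and set
$$
Y^\lambda=D_1(m_1(\lambda))\cap\dots\cap D_\ell(m_\ell(\lambda)).
$$
This scheme has the same points as $X^\lambda$. It is of finite type, because the poles of $g$ are bounded and $\det g$ is fixed. Our main result is the following.

\begin{theorem}\label{T:main}
In types $A_\ell$ and $C_\ell$, in any characteristic, we have $Y^\lambda=X^\lambda$ for every $N$ and every dominant coweight $\lambda$.
\end{theorem}

\begin{remark}\label{R:FM}
Let $k=\mathbb C$. As $N$ varies, $\Gr$ runs through the connected components of the affine Grassmannian of the adjoint group. The Finkelberg--Mirkovi\'c scheme is the subscheme of $\Gr$ defined by (\ref{E:FM}) for all irreducible representations of $H$. This is the definition in \cite[Section 3.1]{BHY}, up to the relabelling $\lambda\mapsto-w_0\lambda$. Every irreducible constituent $V_\eta$ of $\wedge^iV$ satisfies $\langle\lambda,\eta\rangle\le m_i(\lambda)$. Hence this scheme lies between $X^\lambda$ and $Y^\lambda$, and by Theorem \ref{T:main} it is reduced.
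\end{remark}

By \cite{BHY} there are nonreduced Finkelberg--Mirkovi\'c schemes for every simple group of type $B_\ell$ ($\ell\ge3$), $D_\ell$ ($\ell\ge4$), $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$. Together with Remark \ref{R:FM} this gives

\begin{corollary}\label{C:all types}
The reducedness conjecture holds for a simple complex algebraic group if and only if the group is of type $A_\ell$ or $C_\ell$.
\end{corollary}

\subsection{Lattice chains and local models}\label{SS:local models}
Let $G=Sp_n$. Define $e_j\in V((t))$ for all $j\in\Z$ by $e_{j-n}=te_j$, and let $\Gamma_j$ be the $k[[t]]$-span of the $e_r$ with $r\le j$. Then $\Gamma_n=V[[t]]$, the dual lattice of $\Gamma_j$ is $\Gamma_{2n-j}$, and $I$ is the stabilizer of all $\Gamma_j$. For $a,b\in\Z$ let $D_{a,b}\subset G((t))/I$ be the closed subscheme defined by the condition
$$
g\Gamma_b\subset\Gamma_a .
$$
It is of finite type for the same reason as $Y^\lambda$.

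\begin{theorem}\label{T:chains}
Every $D_{a,b}$ is reduced. Hence, by (S1), so is every intersection of these schemes.
\end{theorem}

Let $F/F_0$ be a totally ramified extension of $p$-adic fields of degree $e$, and let $\varpi$ be a uniformizer of $F$. Define $O_F$-lattices $\Gamma_j^F\subset F^n$ as above, with $\varpi$ in place of $t$. Let $J\subset\Z$ be a nonempty set with $J=-J=J+n$.

The local model $M_J$ of \cite{RZ} for $\operatorname{Res}_{F/F_0}GSp_{2\ell}$, also called the naive local model, is a projective $O_{F_0}$-scheme. Its $R$-points are the families of $O_F\otimes R$-submodules
$$
\mathcal F_j\subset\Gamma_j^F\otimes_{O_{F_0}}R,\qquad j\in J,
$$
such that
\begin{enumerate}
\item $\mathcal F_j$ is locally a direct summand of rank $\ell e$ over $R$;
\item the inclusion $\Gamma^F_j\subset\Gamma^F_{j'}$ maps $\mathcal F_j$ into $\mathcal F_{j'}$ for $j<j'$, and the isomorphism $\varpi\colon\Gamma^F_j\to\Gamma^F_{j-n}$ maps $\mathcal F_j$ onto $\mathcal F_{j-n}$;
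\item $\mathcal F_{2n-j}=\mathcal F_j^\perp$;
\item $\det(x\mid\mathcal F_j)=\operatorname{Norm}_{F/F_0}(x)^\ell$ as polynomial functions of $x\in O_F$.
\end{enumerate}
In (3) we use the perfect pairing with values in $O_F\otimes R$. For $O_F\otimes R$-submodules it gives the same orthogonal complement as the customary trace pairing.

\begin{theorem}\label{T:flat}
For all $\ell$, $e$ and $J$ the scheme $M_J$ is flat over $O_{F_0}$, and its special fibre is geometrically reduced.
\end{theorem}

\section{The proof of reducedness}

Fix $1\le i\le\ell$ and a dominant coweight $\lambda$ such that
\begin{equation}\label{E:assumption}
\lambda_i>\lambda_{i+1},\qquad\text{and in type $C_\ell$ also}\quad 2\lambda_i-N\ge2 .
\end{equation}
For a loop $g$ over $X^\lambda$ we have the leading coefficient
$$
M(g)=\bigl(t^{m_i(\lambda)}\wedge^ig\bigr)\big|_{t=0}\in\operatorname{End}(\wedge^iV).
$$
Its entries generate the ideal of $D_i(m_i(\lambda)-1)\cap X^\lambda$ in $X^\lambda$, and
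$$
M(aga')=a(0)M(g)a'(0)\qquad\text{for }a,a'\in G[[t]].
$$
Let $e_+=e_1\wedge\dots\wedge e_i$, and let $e_-^*$ be the coordinate function of $e_{n-i+1}\wedge\dots\wedge e_n$. Both are eigenvectors for $B$. Set
$$
w=t^{-\lambda}w_0 .
$$
Since $\lambda_i>\lambda_{i+1}$, we have $M(w)=\pm\,e_+\otimes e_-^*$. Hence for all $g$ over $X_w$
\begin{equation}\label{E:corner}
M(g)=\sigma(g)\;e_+\otimes e_-^* .
\end{equation}
Here $\sigma$ is a section of $\cL(w_0\omega_i)$ on $X_w$ without zeros on the open orbit, and $\sigma(bg)=\omega_i(b)\sigma(g)$ for $b\in I$.

\begin{example}
Let $G=Sp_4$, $i=2$ and $\lambda=(1,1,-1,-1)$. Near the base point $X^\lambda$ consists of the loops $g=1+t^{-1}x$ with $x\in\mathfrak{sp}_4$ and $x^2=0$, and $M(g)=\wedge^2x$. If $x$ lies in the upper right $2\times2$ block, then $gI\in X_w$ and $\sigma$ is the determinant of that block. The inversions of $w$ are $\epsilon_1-\epsilon_2$ and the triangle
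$$
\begin{array}{ll}
\delta-2\epsilon_1&\\
\delta-\epsilon_1-\epsilon_2\quad&\delta-2\epsilon_2 .
\end{array}
$$
The root $\delta-\epsilon_1-\epsilon_2$ would have the coefficient $2$ in (S4). But it is the midpoint of two other inversions, and we shall see that for this reason it gives no divisor.

For $\lambda=(2,1,0,-1)$ the second condition in (\ref{E:assumption}) fails. Now $\delta-\epsilon_1-\epsilon_2$ is an inversion while $\delta-2\epsilon_2$ is not, and $\sigma$ does have a double zero. Our induction will avoid such pairs $(\lambda,i)$.
\end{example}

\begin{lemma}\label{L:simple zeros}
Under the assumption (\ref{E:assumption}) the zero scheme of $\sigma$ in $X_w$ is reduced.
\end{lemma}
\begin{proof}
We show that the coefficients $\langle w_0\omega_i,\gamma^\vee\rangle$ in (S4) are at most $1$. In type $A_\ell$ this holds for all roots $\gamma$. In type $C_\ell$ we have $w_0=-1$, and the only other roots are $\gamma=-\epsilon_a-\epsilon_b$ with $a<b\le i$.

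For a positive root $\gamma'$ of $G$ we have
$$
w(r\delta-\gamma')=\gamma'+(r-\langle\lambda,\gamma'\rangle)\delta .
$$
So $r\delta-\gamma'$ is an inversion of $w$ if and only if $1\le r\le\langle\lambda,\gamma'\rangle-1$. Set $n_a=\langle\lambda,2\epsilon_a\rangle=2\lambda_a-N$. By (\ref{E:assumption}) we have $n_a\ge2$ for $a\le i$.

Let $\beta=r\delta-\epsilon_a-\epsilon_b$ be an inversion with $a<b\le i$. Then $2\le2r\le n_a+n_b-2$, so
$$
2r=r_a+r_b\qquad\text{with}\quad 1\le r_a\le n_a-1,\quad 1\le r_b\le n_b-1 .
$$
The orthogonal long roots $r_a\delta-2\epsilon_a$ and $r_b\delta-2\epsilon_b$ are inversions with midpoint $\beta$. Since $r_a\equiv r_b\pmod2$, half of their difference is a real root. Name them $\beta_1,\beta_2$ so that $\alpha=(\beta_1-\beta_2)/2$ is positive. Then
$$
s_{\beta_2}\alpha=\beta,\qquad s_{\beta_2}s_\alpha\beta_2=\beta_1,\qquad s_\beta=s_{\beta_2}s_\alpha s_{\beta_2}.
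$$
As $w\beta_2$, $w\beta$ and $w\beta_1$ are negative, we get
$$
w>ws_{\beta_2}>ws_{\beta_2}s_\alpha>ws_\beta .
$$
Hence $X_{ws_\beta}$ has codimension at least three in $X_w$, and $\beta$ does not occur in (S4).
\end{proof}

To pass from $\sigma$ to all entries of $M$ we enlarge the algebra. Take the Dynkin diagram of type $A_\ell^{(1)}$ or $C_\ell^{(1)}$, with vertices $0,1,\dots,\ell$. Add vertices $\underline1,\dots,\underline\ell$, and join $\underline a$ to $a$ by a simple edge. Let $\mathfrak g'$ be the corresponding Kac--Moody algebra, which is symmetrizable, and let $f_{\underline a}$ be its Chevalley generator of weight $-\alpha_{\underline a}$.

We extend a dominant affine weight $\Lambda$ to a weight $\Lambda'$ of $\mathfrak g'$ with $\langle\Lambda',\alpha_{\underline a}^\vee\rangle=1$ for all $a$. Then $V(\Lambda)\subset V(\Lambda')$, and $V_y(\Lambda')=V_y(\Lambda)$ for $y\in\W$. By the degree of a vector of weight $\xi$ in $V(\Lambda')$ we mean the coefficient of $\alpha_{\ui}$ in $\Lambda'-\xi$. The group $G$, which belongs to the vertices $1,\dots,\ell$, preserves the degree.

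\begin{lemma}\label{L:shift}
For $y\in\W$ the operator $f_{\ui}$ gives an isomorphism of $B$-modules from $k_{\omega_i}\otimes V_y(\Lambda)$ onto the component of degree one of $V_{s_{\ui}y}(\Lambda')$.
\end{lemma}
\begin{proof}
Let $K=SL_2$ be the group of the vertex $\ui$. Then $KX_y=X_{s_{\ui}y}$. The space $V_y(\Lambda)$ lies in degree zero, so the unipotent radical of $B_K$ acts trivially on it.

Choose a basis of weight vectors $u$ in $V_y(\Lambda)$. The coroot $\alpha_{\ui}^\vee$ takes on the weight of $u$ the value $1+q_u$, where $q_u\ge0$ is the coefficient of $\alpha_i$ in $\Lambda-\operatorname{wt}(u)$. By (S2), $V_{s_{\ui}y}(\Lambda')$ is the direct sum of Weyl modules for $K$ with highest weight vectors $u$ and highest weights $1+q_u$. In a Weyl module with positive highest weight the vector $f_{\ui}u$ is a basis of the second weight space, in any characteristic. So the vectors $f_{\ui}u$ are linearly independent and span the component of degree one.

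Finally, $f_{\ui}$ commutes with the divided powers of the positive Chevalley generators of $G$, and its weight $-\alpha_{\ui}$ restricts to $\omega_i$ on $T$.
\end{proof}

\begin{lemma}\label{L:extension}
For Schubert varieties $X_y\subset X_v$ in $\Fl$ and a dominant affine weight $\Lambda$, the restriction map
$$
\Ind_B^G\bigl(k_{-\omega_i}\otimes H^0(X_v,\cL_\Lambda)\bigr)\longrightarrow
\Ind_B^G\bigl(k_{-\omega_i}\otimes H^0(X_y,\cL_\Lambda)\bigr)
$$
is surjective.
\end{lemma}
\begin{proof}
We identify $\Fl$ with $G((t))/I$, so that $y,v\in\W$. For $\mathfrak g'$ we have the Schubert varieties $GX_{s_{\ui}y}\subset GX_{s_{\ui}v}$. By (S2) the restriction of sections of $\cL_{\Lambda'}$ from the larger one to the smaller one is surjective, and it is the map
$$
\Ind_B^G\,V_{s_{\ui}v}(\Lambda')^*\longrightarrow\Ind_B^G\,V_{s_{\ui}y}(\Lambda')^* .
$$
This map is the direct sum of its homogeneous components. By Lemma \ref{L:shift}, applied to $y$ and to $v$, the component of degree one is the map in the statement.
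\end{proof}

\begin{lemma}\label{L:one step}
Under the assumption (\ref{E:assumption}) the scheme $D_i(m_i(\lambda)-1)\cap X^\lambda$ is a Schubert union.
\end{lemma}
\begin{proof}
The support of this scheme is $G[[t]]$-stable, so we only have to prove that it is reduced. Let $f\in H^0(X^\lambda,\cO(d))$ vanish at all points where $M$ vanishes. For large $d$ such sections generate the twisted ideal sheaf of the support. So it is enough to show that $f$ lies locally in the ideal generated by the entries of $M$.

Let $X_v=\pi^{-1}(X^\lambda)$ and $\cL_\Lambda=\pi^*\cO(d)\otimes\cL(-w_0\omega_i)$. By (\ref{E:corner}) the section $(a,g)\mapsto f(ag)$ on $G\times X_w$ vanishes wherever $\sigma(g)=0$. By Lemma \ref{L:simple zeros} the quotient
$$
F(a)(g)=f(ag)/\sigma(g)
$$
is regular. It satisfies $F(ab)(g)=\omega_i(b)F(a)(bg)$ for $b\in B$, so
$$
F\in\Ind_B^G\bigl(k_{-\omega_i}\otimes H^0(X_w,\cL_\Lambda)\bigr).
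$$
By Lemma \ref{L:extension} we can extend $F$ from $X_w$ to $X_v$. Since $X_v$ is $G$-stable, the extension lies in $\Ind_B^G(k_{-\omega_i})\otimes H^0(X_v,\cL_\Lambda)$. With (S5) this gives
\begin{equation}\label{E:expansion}
f(ag)=\sigma(g)\sum_j\langle u_j^*,ae_+\rangle\,F_j(ag),\qquad a\in G,\quad gI\in X_w,
\end{equation}
for some $u_j^*\in(\wedge^iV)^*$ and $F_j\in H^0(X_v,\cL_\Lambda)$.

Let $U\subset X^\lambda$ be an affine open set with a trivialization of $\cO(d)$ and a section $x\mapsto g_x\in\mathcal G_N$. Then $\pi^{-1}(U)\cong U\times G/B$. The functional $e_-^*$ is a highest weight vector of weight $-w_0\omega_i$ in $(\wedge^iV)^*$. This module is isomorphic to $\wedge^{n-i}V$ in type $A_\ell$ and to $\wedge^iV$ in type $C_\ell$. So (S5) gives
$$
F_j(g_xh)=\sum_r f_{jr}(x)\,\langle e_-^*,h^{-1}u_r\rangle,\qquad h\in G,
$$
with $f_{jr}\in k[U]$ and $u_r\in\wedge^iV$.

For $x\in U\cap\Gr^\lambda$ we can write $g_xh=ag$ with $a,h\in G$ and $g\in IwI$. By (\ref{E:corner}) we have $M(g_x)=\sigma(g)\,(ae_+)\otimes(e_-^*\circ h^{-1})$, and (\ref{E:expansion}) becomes
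$$
f(x)=\sum_{j,r}f_{jr}(x)\,\langle u_j^*,M(g_x)u_r\rangle .
$$
This identity holds on a dense subset of the reduced scheme $U$, hence on $U$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{T:main}]
For a dominant coweight $\mu$ set $\mu^+=\mu+(1,0,\dots,0,-1)$. It is dominant, and $m_j(\mu^+)=m_j(\mu)+1$ for all $j$. We claim that
\begin{equation}\label{E:descent}
Y^\mu\cap X^{\mu^+}=X^\mu .
\end{equation}

For $1\le i\le\ell+1$ let $Z_i$ be the Schubert union formed by the orbits $\Gr^\nu$ with
$$
m_j(\nu)\le m_j(\mu)\ \text{ for }j<i,\qquad m_j(\nu)\le m_j(\mu)+1\ \text{ for }j\ge i .
$$
Then $Z_1=X^{\mu^+}$ and $Z_{\ell+1}=X^\mu$. The scheme $D_i(m_i(\mu))\cap Z_i$ has the same points as $Z_{i+1}$. So (\ref{E:descent}) follows once we show that it is reduced for each $i\le\ell$. This is clear if $Z_i=Z_{i+1}$.

Otherwise define a coweight $\lambda$ by
$$
m_j(\lambda)=
\begin{cases}
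m_i(\mu)+1-(i-j)(\mu_i+1)&\text{for }1\le j\le i,\\
m_j(\mu)+1&\text{for }i\le j\le\ell .
\end{cases}
$$
Let $\Gr^\nu$ be any orbit in $Z_i\setminus Z_{i+1}$. Then $m_i(\nu)=m_i(\mu)+1$ and $m_{i-1}(\nu)\le m_{i-1}(\mu)$, where $m_0=0$. Hence $\nu_1\ge\dots\ge\nu_i\ge\mu_i+1$, and it follows that $m_j(\nu)\le m_j(\lambda)$ for all $j$. In particular $\lambda_1\ge\nu_1\ge\mu_i+1$. From the definition of $\lambda$ we also have $\lambda_i=\mu_i+1$ and
$$
\lambda_j=\mu_i+1\ \ (1<j\le i),\qquad\lambda_j=\mu_j\ \ (i<j\le\ell),\qquad\lambda_{\ell+1}\le\mu_{\ell+1}.
$$
So $\lambda$ is dominant and $\lambda_i>\lambda_{i+1}$. In type $C_\ell$ we have $2\mu_i\ge N$, so $2\lambda_i-N\ge2$. Thus $\lambda$ satisfies (\ref{E:assumption}).

Since $m_i(\lambda)-1=m_i(\mu)$, Lemma \ref{L:one step} shows that $D_i(m_i(\mu))\cap X^\lambda$ is a Schubert union. We have seen that every point of $Z_i$ lies in $X^\lambda$ or in $D_i(m_i(\mu))$. By Lemma \ref{L:gluing} the scheme $D_i(m_i(\mu))\cap Z_i$ is reduced, and (\ref{E:descent}) is proved.

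Now set $\mu^{(0)}=\mu$ and $\mu^{(r+1)}=(\mu^{(r)})^+$. Every Schubert variety in $\Gr$ lies in some $X^{\mu^{(r)}}$. By (S3) we have $Y^\mu\subset X^{\mu^{(r)}}$ for some $r$. If $r>0$, then (\ref{E:descent}) for $\mu^{(r-1)}$ gives
$$
Y^\mu\subset Y^{\mu^{(r-1)}}\cap X^{\mu^{(r)}}=X^{\mu^{(r-1)}} .
$$
By descending induction $Y^\mu\subset X^\mu$, and the opposite inclusion is clear.
\end{proof}

\section{The proof of flatness}

In this section $G=Sp_n$. Here each step adds a single equation, so the larger algebra is not needed. What we need is the Schubert variety $X$ in Lemma \ref{L:gluing}.

Through its action on the lines $ke_j$ we view $\W$ as the group of permutations $w$ of $\Z$ with
$$
w(j+n)=w(j)+n,\qquad w(1-j)=1-w(j).
$$
For $j<j'$ with $j\not\equiv j'\pmod n$ there is a reflection $s$ which exchanges $j$ and $j'$, and all reflections arise in this way. We have $w<ws$ if and only if $w(j)<w(j')$. The $I$-orbits in $D_{a,b}$ are indexed by the set
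$$
E_{a,b}=\{w\in\W\mid w(j)\le a\text{ for all }j\le b\}.
$$

\begin{lemma}\label{L:E}
If $E_{a,b}$ is nonempty, then it has a largest element in the Bruhat order.
\end{lemma}
\begin{proof}
Loops in $G((t))$ have determinant $1$, so $w\Gamma_b$ is never a proper sublattice of $\Gamma_b$. Hence $E_{a,b}$ is empty for $a<b$, and $E_{b,b}$ is the stabilizer $P_b$ of $\Gamma_b$ in $\W$. This is a finite standard parabolic subgroup. We claim that for $a>b$
\begin{equation}\label{E:product}
E_{a,b}=E_{a,b+1}P_b .
\end{equation}
The inclusion $\supset$ is clear.

Let $w\in E_{a,b}$. Let $b'$ be the least integer greater than $b$ with $b+b'\equiv0\pmod n$, and let $S=\{b+1,\dots,b'\}$. The involution $j\mapsto b+b'+1-j$ preserves $S$ and commutes with $w$. So $w(S)$ is a symmetric set with the same centre and the same cardinality as the interval $S$. Therefore $w(j)\le b+1\le a$ for some $j\in S$.

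If $j=b+1$, then $w\in E_{a,b+1}$. If not, then $j\not\equiv b+1\pmod n$ because $|S|\le n$. Let $s$ be the reflection which exchanges $b+1$ and $j$. It preserves each translate $S+rn$ and fixes all other integers, so $s\in P_b$. Then $ws\in E_{a,b+1}$, and (\ref{E:product}) follows.

Thus $E_{a,b}=P_aP_{a-1}\cdots P_b$. The Demazure product of the longest elements of the factors is the largest element of this set.
\end{proof}

\begin{lemma}\label{L:C}
If the set $C_{a,b}=\{w\in E_{a,b}\mid w(b)=a\}$ is nonempty, then it has a largest element.
\end{lemma}
\begin{proof}
For $\ell=1$ the set has at most one element. Let $\ell>1$, and let $\phi_b$ be the increasing bijection from $\Z$ onto the complement of $\{b,1-b\}+n\Z$ which commutes with $j\mapsto1-j$. It satisfies $\phi_b(j+n-2)=\phi_b(j)+n$. Define $\phi_a$ in the same way.

The map $w\mapsto\phi_a^{-1}w\phi_b$ is a bijection from $\{w\in\W\mid w(b)=a\}$ onto the affine Weyl group of $Sp_{n-2}$. By the description of reflections above, its inverse preserves the Bruhat order. It sends $C_{a,b}$ onto the set $E_{a',b'}$ for $Sp_{n-2}$, where
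$$
a'=\max\{j\mid\phi_a(j)<a\},\qquad b'=\max\{j\mid\phi_b(j)<b\}.
$$
Now apply Lemma \ref{L:E}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{T:chains}]
By (S3) it is enough to fix a Schubert variety $X_v$ and to show that all $D_{a,b}\cap X_v$ are reduced. We use descending induction on $a-b$. For large $a-b$ we have $X_v\subset D_{a,b}$.

Assume the claim for $(a,b)$ and $(a-1,b-1)$. By (S1)
$$
Z=X_v\cap D_{a,b}\cap D_{a-1,b-1}
$$
is a Schubert union. For $D=D_{a-1,b}$ we have $D\cap X_v=D\cap Z$. The orbits in $Z$ which are not in $D$ are indexed by elements of $C_{a,b}$. If this set is empty, then $D\cap Z=Z$. Otherwise let $u$ be its largest element, given by Lemma \ref{L:C}. Every point of $Z$ lies in $X_u$ or in $D$.

We have $X_u\subset D_{a,b}\cap D_{a-1,b-1}$. So a loop $g$ over $X_u$ induces a map
$$
\Gamma_b/\Gamma_{b-1}\longrightarrow\Gamma_a/\Gamma_{a-1},
$$
and $D\cap X_u$ is the zero scheme of this map. The map is a section of $\cL(\chi)$, where $\chi$ is the weight of $e_b$, and it has no zeros on the open orbit. All weights of $V$ satisfy $\langle\chi,\gamma^\vee\rangle\le1$ for all roots $\gamma$. By (S4), $D\cap X_u$ is a Schubert union, and by Lemma \ref{L:gluing}, $D\cap Z$ is reduced. This is the claim for $(a-1,b)$.
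\end{proof}

\begin{proof}[The proof of Theorem \ref{T:flat}]
Let $k$ be an algebraic closure of the residue field of $F_0$, and let $M'$ be the $k$-scheme defined by the conditions (1)--(3) of Subsection \ref{SS:local models}. We relate it to the affine flag variety in the usual way (cf.\ \cite{G1, PR1}).

Identify $O_F\otimes k$ with $k[t]/(t^e)$ by $\varpi\mapsto t$, and $\Gamma_j^F\otimes k$ with $\Gamma_j/t^e\Gamma_j$. We write $\Gamma_j$ also for its extension to $R[[t]]$, and we let $L_j\subset\Gamma_j$ be the preimage of $\mathcal F_j$. Then $M'$ parametrizes the increasing chains of $R[[t]]$-lattices $(L_j)_{j\in J}$ with
\begin{equation}\label{E:chain}
L_{j-n}=tL_j,\qquad L_{2n-j}=t^eL_j^\vee
\end{equation}
and $L_j\subset\Gamma_j$. The inclusions $t^e\Gamma_j\subset L_j$ follow from these by duality.

Let $M''\to M'$ be the scheme of extensions to chains $(L_j)_{j\in\Z}$ which satisfy (\ref{E:chain}) and have successive quotients of rank one. An extension is given by complete flags in the successive quotients of the original chain, compatible with periodicity and duality. These quotients are vector bundles, and the self-dual ones carry perfect alternating forms. So $M''\to M'$ is a product of ordinary and symplectic flag bundles. In particular it is smooth and surjective.

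A complete chain is the same as a lattice $L_n$, self-dual for $t^{-e}$ times the form, with a complete symplectic flag in $L_n/tL_n$. Locally it is therefore equal to $(\tau^{-e}g\Gamma_j)_{j\in\Z}$ with $g\in G(R((t)))$, and $gI$ is unique. Since $\tau\Gamma_j=\Gamma_{j+\ell}$, we get
$$
M''\cong\bigcap_{j\in J}D_{j+\ell e,\,j}.
$$
By Theorem \ref{T:chains}, $M''$ is reduced, and hence so is $M'$. Condition (4) holds at every point of $M'$, because $t$ acts nilpotently on a space of dimension $\ell e$. So $M_J\otimes k=M'$, and the special fibre is geometrically reduced.

By G\"ortz's theorem \cite{G2} (see also \cite{PRS}), $M_J$ is topologically flat, that is, its generic fibre is dense. Let $\varpi_0$ be a uniformizer of $F_0$, and let $\mathcal T\subset\cO_{M_J}$ be the ideal of sections killed by a power of $\varpi_0$. Topological flatness means that $\mathcal T$ is nilpotent. Since the special fibre is reduced, $\mathcal T\subset\varpi_0\cO_{M_J}$, and so $\mathcal T=\varpi_0\mathcal T$. The coherent ideal $\mathcal T$ is killed by a power of $\varpi_0$. Hence $\mathcal T=0$, and $M_J$ is flat.
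\end{proof}

\begin{thebibliography}{KMWY}

\bibitem[BHY]{BHY} M. Besson, J. Hong and H. Yu, \emph{Nonreduced Finkelberg--Mirkovi\'c Schubert schemes}, arXiv:2611.27130.

\bibitem[DC]{DC} C. De Concini, \emph{Symplectic standard tableaux}, Adv. Math. \textbf{34} (1979), 1--27.

\bibitem[DP]{DP} P. Deligne and G. Pappas, \emph{Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques divisant le discriminant}, Compositio Math. \textbf{90} (1994), 59--79.

\bibitem[Fa]{Fa} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. \textbf{5} (2003), 41--68.

\bibitem[FM]{FM} M. Finkelberg and I. Mirkovi\'c, \emph{Semi-infinite flags I. Case of global curve $\mathbb P^1$}, Amer. Math. Soc. Transl. Ser. 2 \textbf{194} (1999), 81--112.

\bibitem[G1]{G1} U. G\"ortz, \emph{On the flatness of local models for the symplectic group}, Adv. Math. \textbf{176} (2003), 89--115.

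\bibitem[G2]{G2} U. G\"ortz, \emph{Topological flatness of local models in the ramified case}, Math. Z. \textbf{250} (2005), 775--790.

\bibitem[HE]{HE} M. Hochster and J. A. Eagon, \emph{Cohen--Macaulay rings, invariant theory, and the generic perfection of determinantal loci}, Amer. J. Math. \textbf{93} (1971), 1020--1058.

\bibitem[KMW]{KMW} J. Kamnitzer, D. Muthiah and A. Weekes, \emph{On a reducedness conjecture for spherical Schubert varieties and slices in the affine Grassmannian}, Transform. Groups \textbf{23} (2018), 707--722.

\bibitem[KMWY]{KMWY} J. Kamnitzer, D. Muthiah, A. Weekes and O. Yacobi, \emph{Reducedness of affine Grassmannian slices in type $A$}, Proc. Amer. Math. Soc. \textbf{146} (2018), 861--874.

\bibitem[KWWY]{KWWY} J. Kamnitzer, B. Webster, A. Weekes and O. Yacobi, \emph{Yangians and quantizations of slices in the affine Grassmannian}, Algebra Number Theory \textbf{8} (2014), 857--893.

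\bibitem[K1]{K1} S. Kumar, \emph{Proof of the Parthasarathy--Ranga Rao--Varadarajan conjecture}, Invent. Math. \textbf{93} (1988), 117--130.

\bibitem[K2]{K2} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progr. Math. 204, Birkh\"auser, 2002.

\bibitem[LS]{LS} T. Lam and M. Shimozono, \emph{Quantum cohomology of $G/P$ and homology of affine Grassmannian}, Acta Math. \textbf{204} (2010), 49--90.

\bibitem[L]{L} P. Littelmann, \emph{Contracting modules and standard monomial theory for symmetrizable Kac--Moody algebras}, J. Amer. Math. Soc. \textbf{11} (1998), 551--567.

\bibitem[M1]{M1} O. Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac--Moody g\'en\'erales}, Ast\'erisque \textbf{159--160} (1988).

\bibitem[M2]{M2} O. Mathieu, \emph{Construction d'un groupe de Kac--Moody et applications}, Compositio Math. \textbf{69} (1989), 37--60.

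\bibitem[MWY]{MWY} D. Muthiah, A. Weekes and O. Yacobi, \emph{On a conjecture of Pappas and Rapoport about the standard local model for $GL_d$}, J. Reine Angew. Math. \textbf{772} (2021), 175--185.

\bibitem[PR1]{PR1} G. Pappas and M. Rapoport, \emph{Local models in the ramified case II. Splitting models}, Duke Math. J. \textbf{127} (2005), 193--250.

\bibitem[PR2]{PR2} G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. \textbf{219} (2008), 118--198.

\bibitem[PRS]{PRS} G. Pappas, M. Rapoport and B. Smithling, \emph{Local models of Shimura varieties I. Geometry and combinatorics}, Handbook of Moduli, Vol. III, International Press, 2013, 135--217.

\bibitem[Po]{Po} P. Polo, \emph{Vari\'et\'es de Schubert et excellentes filtrations}, Ast\'erisque \textbf{173--174} (1989), 281--311.

\bibitem[PT]{PT} M. Primc and G. Trup\v cevi\'c, \emph{Linear independence for $C_\ell^{(1)}$ by using $C_{2\ell}^{(1)}$}, arXiv preprint, March 2024.

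\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

\end{thebibliography}

\end{document}
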